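# Functorial Hironaka desingularization of quasi-excellent ℚ-schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Noetherian quasi-excellent ℚ-scheme has a desingularization, functorial for all regular morphisms, whose centres are regular, have normal crossings with the exceptional divisor, and lie in the maximal Hilbert–Samuel locus. Marked ideals on excellent regular ℚ-schemes likewise have functorial resolutions. No derivations, local embeddings, or dimension hypotheses are assumed.

## 1. Results

All schemes are Noetherian ℚ-schemes, and *qe* means quasi-excellent.

A *boundary* on $X$ is a finite ordered family $E$ of locally principal closed subschemes. Write $E(x)$ for the members through $x$. The boundary is *snc* if $X$ is regular and, at each $x$, equations of the members of $E(x)$ form part of a regular system of parameters.

A regular closed subscheme $C$ has *normal crossings with $E$* if, near each of its points, the members not containing $C$ restrict to an snc boundary on $C$. It is *permissible* if also $X$ is normally flat along $C$. On blowing up $C$, we replace each $H\in E$ by its pullback minus the exceptional divisor over those components of $C$ that lie in $H$. We then append the exceptional divisor.

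An assignment of blow-up sequences is *functorial* if it commutes with pullback by all regular morphisms, after empty blow-ups are omitted.

**Theorem A.** *To every qe scheme $X$ with a boundary $E$, possibly empty, one can functorially assign a finite sequence of blow-ups $X=X_0\leftarrow\dots\leftarrow X_t$ with permissible centres $C_j$, such that:*

1. *$X_t$ is regular and its boundary is snc.*
2. *$C_j$ lies in the maximal locus of the normalized Hilbert–Samuel function $h$ of §3.*
3. *Either $C_j\subset\operatorname{Sing}X_j$, or $X_j$ is regular and $C_j$ lies in the support of the boundary. In particular, all centres lie over $\operatorname{Sing}X\cup\operatorname{supp}E$.*
4. *Suppose that an open subscheme of $X$ is closed in a regular scheme $W$ with an snc boundary restricting to $E$. Then, in the induced blow-ups of $W$, all boundaries are snc and all centres have normal crossings with them.*

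**Theorem B.** *Let $X$ be regular and excellent, $E$ an snc boundary, $I$ a coherent ideal and $d\ge1$. There is a functorial resolution of the marked ideal $(I,d)$. That is, the centres are regular, have normal crossings with the boundary, and lie where the current ideal has order at least $d$. At each step the ideal is divided by the $d$-th power of the exceptional ideal, and finally it has order less than $d$ everywhere.*

For $d=1$ this is strong principalization. Theorem A removes generically non-reduced components, as the corresponding theorem in [BMT] does. Part (a) below keeps them.

**Corollary C.** *(a) Every qe scheme $X$ has a functorial sequence of blow-ups with nowhere dense permissible centres, after which the reduction is regular and the scheme is normally flat along it. Open sets on which this already holds are not modified.*

*(b) Let $Y$ be any Noetherian scheme admitting a regular morphism $g$ to a qe scheme $X$. Then the pullback of the sequence for $(X,\emptyset)$, with empty blow-ups omitted, is independent of $X$ and $g$.*

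### Previous results

- Hironaka [H64] obtained permissible centres, without functoriality, for schemes of finite type over local qe rings.
- Bierstone, Milman and Temkin [BMT, Theorem 6.1], building on [BM97, BM08], obtained permissible centres and functoriality for *varieties*. They also proved Theorem B for varieties.
- Temkin [T12, T18] obtained functorial desingularization of all qe schemes with regular centres. His centres need not be normally flat, and need not have normal crossings with the boundary. He points out that his method gives neither centres in the Hilbert–Samuel locus nor Corollary C(a) [T12, §§1.2–1.3], and that it does not give strong principalization [T18, §1.1].
- McQuillan [McQ] and Temkin [T25] treat excellent schemes by *weighted*, stack-theoretic blow-ups. Extending the classical algorithms with history to qe schemes is stated as an open question in [T25, §1.1.2].

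### What is new

We obtain permissibility and functoriality together on all qe schemes, by showing that a classical algorithm runs directly on them. Corollary C(b) answers, for this algorithm, the question in [BMT, Remarks 7.6(2)].

There are two main new steps. The first describes the classical invariants, *history included*, by monomial valuations (§4). The second proves their semicontinuity by an ultraproduct of transversal slices (§5). Maximal contact is only used formally and never has to descend.

The recursion itself is due to Hironaka, Villamayor and Bierstone–Milman. We record exceptional exponents and treat the monomial case as in [EV]. Section 3 adapts the standard-basis method of [BM97] to complete rings. Describing the invariant *without* history by weighted centres is the idea of [ATW, McQ]. The limits in §5 are cataproducts in the sense of [S].

We do not claim that, on varieties, our centres coincide with those of [BM97]. Unlike [T18], we may modify points where a nonempty initial boundary is already snc.

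## 2. Preliminaries

A *complete ring* is a complete Noetherian local ℚ-algebra $A$. It has a presentation $A=R/J$ with $R$ complete regular. We can take this *minimal*, meaning $J\subset\mathfrak m^2$, and any two minimal presentations are isomorphic over $A$.

A *regular extension* is a flat local homomorphism with regular closed fibre. A regular extension of complete rings has the form
$$k[[\xi]]/J\longrightarrow k'[[\xi,u]]/(J),\tag{2.1}$$
for any given presentation of its source. Indeed, in characteristic zero $k$ extends to a coefficient field $k'$ of the target. Lift regular parameters of the closed fibre to $u$. The resulting surjection is a map of flat algebras that is bijective on closed fibres, so it is bijective.

A *marked set* $\mathcal G$ on a regular local ring is a finite set of pairs $(g,d)$, with $d$ a positive integer. For a valuation $v$ put $v(\mathcal G)=\min v(g)/d$. Put $\operatorname{cosupp}\mathcal G=\{\mathfrak p:\operatorname{ord}_{\mathfrak p}\mathcal G\ge1\}$. Under a blow-up with exceptional equation $t$, the *transform* of $(g,d)$ is $(g/t^d,d)$.

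Write $P_A(T)=\sum_l\dim(\mathfrak m^l/\mathfrak m^{l+1})T^l$. We order $1+T\mathbb Z[[T]]$ lexicographically; this order is compatible with multiplication.

We use the following known facts.

- For qe $X$, the morphisms $\operatorname{Spec}\widehat{\mathcal O}_{X,x}\to X$ are regular, and integral closed subschemes have dense open regular locus. Schemes of finite type over $X$ are qe.
- In a regular local ring, $\operatorname{ord}_{\mathfrak p}g\le\operatorname{ord}g$. If $R/\mathfrak p$ is regular, then $\operatorname{ord}_{\mathfrak p}g\ge d$ means $g\in\mathfrak p^d$.
- *Bennett's criterion* [B]: if $A/\mathfrak p$ is regular of dimension $\delta$, then $A$ is normally flat along $\mathfrak p$ if and only if $P_A=P_{A_{\mathfrak p}}/(1-T)^\delta$.
- *Maclagan's theorem* [M]: antichains of monomial ideals in a fixed polynomial ring are finite. Hence only finitely many monomial ideals have a given Hilbert series. By Ramsey's theorem and the ascending chain condition, it also follows that the Hilbert series of graded quotients of that ring are well ordered.

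Call a function to a totally ordered set *semicontinuous* if it takes finitely many values and all sets $\{\varphi\ge a\}$ are closed.

**Lemma 2.1.** *(a) Suppose that for every point $\eta$ we have $\varphi\ge\varphi(\eta)$ on $\overline{\{\eta\}}$, with equality on a dense open subset. Then $\varphi$ is semicontinuous.*

*(b) Let $X_0\leftarrow X_1\leftarrow\cdots$ be proper morphisms, and let $\varphi_j$ be semicontinuous functions on $X_j$ that do not increase along the tower. Suppose that the values over each point of $X_0$ form a well-ordered set. Then $\max\varphi_j$ cannot decrease strictly forever.*

*Proof.* (a) By Noetherian induction there are finitely many level sets, all constructible. Constructible sets stable under specialization are closed.

(b) Suppose it does. The images in $X_0$ of the sets $\{\varphi_j\ge\max\varphi_l\text{ for some }l\}$ are closed, nonempty and decreasing. Choose $x$ in all of them. The maximum of $\varphi_j$ over $x$ is eventually a constant $\psi$. Then $\psi\ge\max\varphi_l$ for some $l$, while $\psi\le\max\varphi_j$ for all $j$. This is a contradiction. ∎

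## 3. The Hilbert–Samuel function

For a proper ideal $J$ of a regular local ring $R$, let $\operatorname{bh}J$ be the largest height of a minimal prime of $J$. Put
$$\pi(R,J)=(1-T)^{\dim R}P_{R/J},\qquad h(R,J)=\pi(R,J)\,(1-T)^{-\operatorname{bh}J}.$$
By (2.1) and flatness, both are unchanged by regular extensions of $R$, including completion.

For complete $A=R/J$ we have $h=(1-T)^qP_A$, where $q$ is the least dimension of a component of $\operatorname{Spec}A$. So $h$ depends only on $A$. (Compare [BMT, §6.3] and [CJS].) Put $h(x)=h(\widehat{\mathcal O}_{X,x})$. The coefficient of $T$ shows that $h(x)\ge1$, with equality exactly at regular points.

Let $R=S[[y_1,\dots,y_r]]$ with $S$ complete regular. Let $B\subset\mathbb N^r$ be closed under decreasing coordinates. Let $\alpha_i$ be the minimal elements of its complement, and assume $d_i:=|\alpha_i|\ge2$. Write $S[[y]]_B$ for the series involving only the $y^\beta$ with $\beta\in B$. Consider generators $f_i=\sum c_{i\alpha}y^\alpha$ of $J$ such that:

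- **(B1)** $f_i\in y^{\alpha_i}+S[[y]]_B$ and $\operatorname{ord}f_i=d_i$.
- **(B2)** The $y^\beta$, $\beta\in B$, generate the $S$-module $S[y]/(\Phi_i)$, where $\Phi_i=\sum_{|\alpha|=d_i}c_{i\alpha}y^\alpha$.
- **(B3)** $J\cap S[[y]]_B=0$.
- **(B4)** Each $y_j$ lies in the ideal generated by the $\partial_y^\gamma f_i$ with $|\gamma|=d_i-1$.

By Nakayama's lemma, (B2) can be checked modulo $\mathfrak m_S$. A *basis* of $J$ is a marked set which, up to multiplying its elements by units, has this form $f=\{(f_i,d_i)\}$. By (B4), $\operatorname{cosupp}f\subset V(y)$.

**Lemma 3.1.** *Every $J\subset\mathfrak m^2$ has a basis.*

*Proof.* Write $R=k[[y,w]]$, with the initial ideal $\operatorname{in}J$ generated by forms in $y_1,\dots,y_r$ and $r$ minimal. Put $S=k[[w]]$. For the degree-lexicographic order, the set of least exponents of elements of $J$ is $(\mathbb N^r\setminus B)\times\mathbb N^{\dim S}$ for some $B$. This gives (B3).

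Hironaka's division theorem (see [BM97]) gives generators $f_i\in y^{\alpha_i}+S[[y]]_B$ with least monomial $y^{\alpha_i}$. The form $\operatorname{in}f_i$ is the unique element of $\operatorname{in}J$ of this shape, so it lies in $k[y]$. Thus (B1) and (B2) hold.

In characteristic zero, a form of degree $d$ is a polynomial in its derivatives of order $d-1$. By minimality of $r$, some $r$ of the derivatives in (B4) have linear parts forming a basis of $\langle y\rangle$. These generate an ideal $(y-\phi)$ with $\phi\in(\mathfrak m_S)^{\oplus r}$. Replacing $y$ by $y-\phi$ preserves $S[[y]]_B$, $\partial_y$ and (B1)–(B3), and gives (B4). ∎

**Lemma 3.2.** *Assume (B1)–(B4).*

*(a) We have $R=J\oplus S[[y]]_B$, and the projection $\rho$ to the second summand preserves each $\mathfrak m^l$. Hence $\pi(R,J)=\pi_B:=(1-T)^r\sum_{\beta\in B}T^{|\beta|}$.*

*(b) Let $\phi:S\to S'$ be any homomorphism to a complete regular ring, and let $0\ne t\in S'$. Suppose that each $f_i'=\sum\phi(c_{i\alpha})t^{|\alpha|-d_i}y'^\alpha$ lies in $R'=S'[[y']]$ and has order at least $d_i$. Then the $f_i'$ satisfy (B1)–(B4) for $J'=(f_i')$. The ring $R'/J'$ has no $t$-torsion. If $\phi$ is injective, so is the map $R/J\to R'/J'$ given by $y=ty'$.*

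*Proof.* (a) For $l>0$, let $\mathfrak g_l\subset\mathfrak m_S^l$ be generated by the products of coefficients $c_{i\alpha}$, $|\alpha|<d_i$, for which $\sum(d_i-|\alpha|)\ge l$. Put $\mathfrak g_l=S$ for $l\le0$, and
$$\mathfrak F_l=\Big\{\sum a_\alpha y^\alpha:a_\alpha\in\mathfrak g_{l-|\alpha|}\Big\}\subset\mathfrak m^l .$$
By (B2), write $y^\alpha=\sigma_\alpha+\sum q_{\alpha i}\Phi_i$, homogeneously in $y$, with $\sigma_\alpha\in S[[y]]_B$. Put $\varepsilon_\alpha=\sum q_{\alpha i}(\Phi_i-f_i)\in\mathfrak F_{|\alpha|}$.

Extend $\sigma$ and $\varepsilon$ to continuous $S$-linear operators on $R$. They preserve $\mathfrak F_l$ and $\mathfrak m^l$, and $g\equiv\sigma g+\varepsilon g\pmod J$. If $y$ has weight 1 and $\mathfrak m_S$ has weight 2, then $\varepsilon$ strictly raises weighted order. So $\rho=\sum_{n\ge0}\sigma\varepsilon^n$ converges. By (B3), it is the required projection.

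(b) Conditions (B1), (B2) and (B4) follow by substitution. For (B3), write $\rho(y^\alpha)=\sum\rho_{\alpha\beta}y^\beta$, with $\rho_{\alpha\beta}\in\mathfrak g_{|\alpha|-|\beta|}$. By hypothesis $\phi(\mathfrak g_l)\subset t^l\mathfrak m_{S'}^l$ for $l\ge0$. Therefore
$$\rho'(y'^\alpha)=\sum_\beta t^{|\beta|-|\alpha|}\phi(\rho_{\alpha\beta})y'^\beta$$
defines a continuous $S'$-linear projection onto $S'[[y']]_B$.

Since $\rho(y^\gamma f_i)=0$ and ideals of $S$ are closed,
$$\sum_{|\alpha|<L}c_{i\alpha}\rho_{\alpha+\gamma,\beta}\in\mathfrak g_{L+|\gamma|-|\beta|}.$$
Apply $\phi$, multiply by $t^{|\beta|-|\gamma|-d_i}$, and let $L\to\infty$. This gives $\rho'(y'^\gamma f_i')=0$. So $\rho'$ kills $J'$, which proves (B3). The last two assertions follow from $R'/J'\cong S'[[y']]_B$. ∎

**Lemma 3.3.** *Let $J'$ be a proper ideal of a complete regular ring $R'=S'[[y]]$, containing elements $f_i'\in y^{\alpha_i}+S'[[y]]_B$. Suppose that the $y^\beta$, $\beta\in B$, generate each $R'/(J'+(y)^l)$ over $S'$. Then $\pi(R',J')\le\pi_B$, and equality implies $\operatorname{ord}f_i'\ge d_i$.*

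*Proof.* Write $S'=k'[[w]]$. The monomials $w^\gamma y^\beta$ of degree less than $l$, with $\beta\in B$, span $R'/(J'+\mathfrak m^l)$. This gives the inequality, and in case of equality they are independent. Modulo $\mathfrak m^{d_i}$, the element $f_i'\in J'$ is a combination of them, so that combination is zero. ∎

**Proposition 3.4.** *Let $f$ be a basis of $J\subset R$.*

*(a) It remains a basis after a complete regular extension of $R$.*

*(b) At a prime $\mathfrak p\supset J$, both $\pi$ and $h$ are at most their values at $\mathfrak m$. For each of them, equality holds exactly when $\mathfrak p\in\operatorname{cosupp}f$. In that case $f$ is a basis in $\widehat{R_{\mathfrak p}}$.*

*(c) Blow up a regular centre $V(\mathfrak c)\subset\operatorname{cosupp}f$. Let $x'$ lie over $\mathfrak m$, with completed local ring $R'$, and let $J'$ be the strict transform of $J$. If $J'$ is proper, then $h(R',J')\le h(R,J)$. The transform $f'$ has order at least 1 at $x'$ exactly when $J'$ is proper and equality holds. In that case $f'$ is a basis of $J'$.*

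*Proof.* Part (a) follows from (2.1) and Lemma 3.2(b).

In (b) and (c), $\operatorname{bh}$ cannot increase, since surviving components keep their codimension. It is unchanged if $R/J$ injects into the new quotient ring, since then every component survives.

(b) Map $R$ to $R[[\theta]]$ over $S$ by $y\mapsto y+\theta$. The image of $f_i$ lies in $\theta^{\alpha_i}+R[[\theta]]_B$. The generation hypothesis of Lemma 3.3 holds modulo $\mathfrak m_R$, by Lemma 3.2(a). So it holds over $R$, and hence over $\widehat{R_{\mathfrak p}}$.

The induced map $R_{\mathfrak p}\to\widehat{R_{\mathfrak p}}[[\theta]]$ is a regular extension. Lemma 3.3 therefore gives $\pi(R_{\mathfrak p},J)\le\pi_B$, with equality only if $\mathfrak p\in\operatorname{cosupp}f$. Conversely, a prime in the cosupport contains $y$. Apply Lemma 3.2(b) to $S\to\widehat{S_{\mathfrak p\cap S}}$ with $t=1$.

(c) Since $y\in\mathfrak c$, we can write $S=k[[w,u]]$ and $\mathfrak c=(y,w)$. The forms $\operatorname{in}f_i$ lie in $k[y,w]$. They satisfy (B1)–(B4) in $k[[w]][[y]]$; for (B3), use Lemma 3.2(a).

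The fibre of the blow-up over $\mathfrak m$ is $\mathbb P=\operatorname{Proj}k[y,w]$. It is cut out at $x'$ by part of a regular system of parameters, and $f_i'$ restricts to the dehomogenization of $\operatorname{in}f_i$. Let $\mathfrak q$ be the homogeneous prime of $x'$. If $J'$ is proper, the elementary inequality $P_A\le P_{A/(a)}/(1-T)$ and part (b) give
$$\pi(R',J')\le\pi(\mathcal O_{\mathbb P,x'},(\operatorname{in}f))=\pi(k[y,w]_{\mathfrak q},(\operatorname{in}f))\le\pi_B .$$

Suppose equality holds. Then $\mathfrak q\in\operatorname{cosupp}(\operatorname{in}f)$, so $y\in\mathfrak q$. We can thus take $t\in S$ and $R'=S'[[y']]$, where $y'=y/t$ and $S'$ is a completed local ring of the blow-up of $\operatorname{Spec}S$. Moreover $f_i'\equiv\Phi_i(y')\pmod{\mathfrak m_{S'}}$. Lemma 3.3 now gives $\operatorname{ord}f_i'\ge d_i$.

Conversely, suppose $\operatorname{ord}f_i'\ge d_i$ for all $i$. Again $y\in\mathfrak q$, and Lemma 3.2(b) applies to $S\subset S'$. As $R'/(f')$ has no $t$-torsion, $(f')=J'$. The remaining claims follow from that lemma. ∎

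**Corollary 3.5.** *A qe scheme $X$ is normally flat along a regular closed subscheme if and only if $h$ is locally constant on it. The function $h$ is semicontinuous, and it does not increase under permissible blow-ups.*

*Proof.* If a prime $\mathfrak p$ of $A=\widehat{\mathcal O}_{X,x}$ lies over $\eta$, then $\widehat{A_{\mathfrak p}}$ is a regular extension of $\widehat{\mathcal O}_{X,\eta}$. So (b) and Bennett's criterion give the first claim. Semicontinuity follows from (b), generic regularity, generic normal flatness and Lemma 2.1(a). The last claim is (c). ∎

## 4. The invariants

### Monomial valuations

A *monomial valuation* $v$ on a complete regular ring is the weighted order defined by regular parameters $\xi_j$ and positive rational weights $e_j$. The ideal $\{v\ge a\}$ is generated by the $\xi^\gamma$ with $\gamma\cdot e\ge a$. Let $e_1$ be the largest weight.

- **(V1)** Elements of order one have value at most $e_1$. By the Leibniz rule, a derivation lowers values by at most $e_1$.
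- **(V2)** If the ring is $S[[z]]$ and $v(z)=e_1$, then $v|_S$ is monomial with the remaining weights, and $v(\sum g_jz^j)=\min(v(g_j)+je_1)$.

To see (V2), note that the linear part of $z$ involves a parameter of largest weight, say $\xi_1$. Then $z$ and the $\xi_j|_{z=0}$, $j\ge2$, are regular parameters with values at least $e_1,e_2,\dots$. The weighted ideals they define are contained in the original ones and have the same finite colength, so they are equal.

### States

We treat two cases together. In both, $X$ is qe with boundary $E$.

- **(H)** A series $h^*$ with $h\le h^*$ on $X$ is given, and $Z_0=\{h=h^*\}$.
- **(M)** The data of Theorem B are given, and $Z_0=\{\operatorname{ord}I\ge d\}$.

The set $Z_0$ is closed. In case (M) this follows from Lemma 2.1(a), because the order is generically constant along a regular subscheme.

A *state of depth $c$* consists of:

- subfamilies $E=E_{-1}\supset E_0\supset\dots\supset E_c$, with $E_0=E$ in case (M);
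- integers $s_0,\dots,s_c\ge0$;
- locally constant functions $a_{i,H}:H\to\mathbb Q_{\ge0}$, for $0\le i\le c$ and $H\in E_i$;
- for $0\le i<c$, a rational $\nu_i^*>0$ and an integer $N_i>0$ such that $N_i\nu_i^*$ and all $N_ia_{i,H}$ are integral.

A state can be truncated to any smaller depth. Put $O_i=E_{i-1}\setminus E_i$; these are the "old" divisors at level $i$. Define inductively
$$F_i=\{x\in Z_i:|O_i(x)|=s_i\},\qquad \nu_i(x)=\mu_i(x)-\sum_{H\in E_i(x)}a_{i,H}(x),$$
$$Z_{i+1}=\{x\in F_i:\nu_i(x)=\nu_i^*\}.$$
It remains to define $\mu_i$ on $F_i$. By truncation, it suffices to define $\mu_c$.

### Witnesses

A *formal point over $x$* is a complete regular extension $A$ of $\widehat{\mathcal O}_{X,x}$. A *frame* on $A$ consists of a minimal presentation $A=R/J$, lifts $x_H\in R$ of equations of the $H\in E(x)$, and a marked set $\mathcal P_0$. In case (H), $\mathcal P_0$ is a basis of $J$. In case (M), $J=0$ and $\mathcal P_0$ consists of generators of $IA$, each marked by $d$.

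Let $x\in F_c$ and let $b\ge1$ be rational. Put $b_c=b$ and, for $i=c,\dots,1$,
$$b_{i-1}=\max\Big\{b_i,\ \nu_{i-1}^*b_i+\sum_{H\in E_{i-1}(x)}a_{i-1,H}(x)\,b(H)\Big\}.\tag{4.1}$$
Here $b(H)=b_j$ for $H\in O_j$, and $b(H)=1$ for $H\in E_c$.

A *$b$-witness* on $A$ is a monomial valuation $v$ on $R$, with weights $(b_1,\dots,b_c,1,\dots,1)$, such that
$$v(\mathcal P_0)\ge b_0,\qquad v(x_H)\ge b_0\ \ (H\in O_0(x)),\qquad v(x_H)=b(H)\ \ (H\in E_0(x)).$$
Define $\mu_c(x)$ as the supremum in $[1,\infty]$ of those $b$ for which $\widehat{\mathcal O}_{X,x}$ has a $b$-witness.

**Lemma 4.1.** *The existence of a $b$-witness does not depend on the frame.*

*Proof.* This is clear in case (M). In case (H) we may fix $R$. We first show, by a form of Hironaka's trick, that the condition $v(\mathcal P_0)\ge b_0$ is independent of the basis.

Rescale so that the weights $e_j$ and $e=b_0$ are integers; then $e_j\le e$. Start from $R[[s]]$. At step $l=1,\dots,e$, blow up the ideal generated by $s$ and the current coordinates $\xi_j$ with $e_j\ge l$. Then pass to the origin of the $s$-chart.

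The first $l$ centres lie in the successive cosupports exactly when, for all $l'\le l$, every monomial $\xi^\gamma$ of every $f_i$ satisfies $\sum_j\gamma_j\min(e_j,l')\ge l'd_i$. Since $\min(e_j,l')\ge e_jl'/e$, all $e$ centres do so exactly when $v(\mathcal P_0)\ge b_0$. By Proposition 3.4, this means that each centre lies in the locus $\{h=h(A)\}$ of the strict transform. That condition does not involve the basis.

Finally, $v(\mathcal P_0)\ge b_0$ implies $v(J)\ge2b_0$. So the choice of the $x_H$ is immaterial. ∎

### Charts

Let $x\in Z_c$. A *chart of depth $c$* on a formal point over $x$ consists of a frame, a tower of complete regular subrings
$$R=R_0\supset\dots\supset R_c,\qquad R_{i-1}=R_i[[z_i]],$$
and elements $m_i\in R_i$ for $i<c$, subject to (C1)–(C3) below. To state these, define recursively
$$\mathcal Q_i=\mathcal P_i\cup\{(x_H,1):H\in O_i(x)\},\qquad\mathcal G_0=\mathcal Q_0,$$
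$$\mathcal G_i=\Big\{(g_j,d-j):\Big(\sum_l g_lz_i^l,d\Big)\in\mathcal Q_i,\ j<d\Big\}\quad(i\ge1),$$
$$\mathcal N_i=\{(g^{N_i}/m_i^d,\ N_i\nu_i^*d):(g,d)\in\mathcal G_i\},\qquad\mathcal P_{i+1}=\mathcal G_i\cup\mathcal N_i .$$
Thus $\mathcal G_i$ and $\mathcal P_{i+1}$ are the coefficient and companion data on $R_i$. The conditions are:

- **(C1)** For $i\le c$, the $x_H$ with $H\in E_i(x)$ are part of a regular system of parameters of $R_i$. For $i<c$, $m_i$ is a unit times $\prod_{H\in E_i(x)}x_H^{N_ia_{i,H}(x)}$.
- **(C2)** For $i<c$ and $H\in E_i(x)$, we have $\operatorname{ord}_{(x_H)}\mathcal G_i\ge a_{i,H}(x)$. So the elements of $\mathcal N_i$ lie in $R_i$.
- **(C3)** For $i<c$, there is $(g,d)\in\mathcal N_i$ in which the coefficient of $z_{i+1}^d$ is a unit and that of $z_{i+1}^{d-1}$ is zero. So $\partial_{z_{i+1}}^{d-1}g$ is a unit times $z_{i+1}$.

The chart is *full* if $x\in F_c$ and (C2) also holds for $i=c$. A chart *at $x$* is a chart on $\widehat{\mathcal O}_{X,x}$. Write $V_i=V(z_1,\dots,z_i)\cong\operatorname{Spec}R_i$.

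A state is *sound* if:

- $|O_i(x)|\le s_i$ on $Z_i$ for $i\le c$, and $\nu_i\le\nu_i^*$ on $F_i$ for $i<c$;
- for $i\le c$, every $x\in Z_i$ has a chart of depth $i$, which can be chosen full if $x\in F_i$.

**Proposition 4.2.** *Let $x\in F_c$, and take a chart of depth $c$ on a formal point $A$ over $x$. Then $A$ has a $b$-witness if and only if $\operatorname{ord}\mathcal G_c\ge b$. If there is a chart of depth $c$ at $x$, then every chart on every such $A$ satisfies $\operatorname{ord}\mathcal G_c=\mu_c(x)$.*

*Proof.* If a valuation satisfies $v(x_H)=b(H)$ for all $H\in E_{i-1}(x)$, then (4.1) says precisely that
$$v(\mathcal P_i)\ge b_i\iff v(\mathcal G_{i-1})\ge b_{i-1}.\tag{4.2}$$

Suppose $\operatorname{ord}\mathcal G_c\ge b$. Extend the order of $R_c$ to $R$ by giving $z_i$ weight $b_i$. We descend on $i$. From $v(\mathcal G_i)\ge b_i$ we get $v(\mathcal Q_i)\ge b_i$. For $i\ge1$ and $H\in O_i(x)$, (V1) in $R_{i-1}$ then gives $v(x_H)=b_i$. Now (4.2) gives $v(\mathcal G_{i-1})\ge b_{i-1}$. At $i=0$ we conclude that $v$ is a witness.

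Conversely, let $v$ be any witness. We show by ascending induction that $v|_{R_i}$ is monomial with weights $(b_{i+1},\dots,b_c,1,\dots,1)$ and that $v(\mathcal G_i)\ge b_i$. This holds for $i=0$. If it holds for $i-1$, then $v(\mathcal Q_i)\ge b_i$ by (4.2). By (C3) and (V1), $v(z_i)=b_i$. Then (V2) gives the claim for $i$. For $i=c$ it says $\operatorname{ord}\mathcal G_c\ge b$.

For the last assertion, induction on $c$ gives $\operatorname{ord}\mathcal P_c\ge1$, and hence $\operatorname{ord}\mathcal G_c\ge1$, in every chart. So all charts on $A$ give the same order. By (2.1) and Proposition 3.4(a), a chart at $x$ extends to a chart on $A$ with the same order. ∎

**Lemma 4.3.** *In a sound state, take a chart of depth $c$ at $x\in F_c$. The preimage of $F_c$ in $\operatorname{Spec}\widehat{\mathcal O}_{X,x}\subset\operatorname{Spec}R$ is $\operatorname{cosupp}\mathcal G_c\subset V_c$. If a prime $\mathfrak p$ in this set lies over $\eta$, the chart induces a chart on the formal point $\widehat{R_{\mathfrak p}}/(J)$ over $\eta$. In particular, $\mu_c(\eta)=\operatorname{ord}_{\mathfrak p\cap R_c}\mathcal G_c$.*

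*Proof.* The ring in question is a formal point because $X$ is qe. By Proposition 3.4(b), or trivially in case (M), the preimage of $Z_0$ is $\operatorname{cosupp}\mathcal P_0$, and frames localize there. A generization of $x$ in $Z_i$ lies in $F_i$ exactly when it lies on all members of $O_i(x)$. This proves the case $c=0$.

Let $c>0$, and let $\mathfrak p$ lie over $\eta\in F_{c-1}$. By induction and Proposition 4.2, the order of $\mathcal N_{c-1}$ at $\mathfrak p$ is $\nu_{c-1}(\eta)/\nu_{c-1}^*\le1$. So $\eta\in Z_c$ exactly when $\mathfrak p\in\operatorname{cosupp}\mathcal P_c$.

In that case $z_c\in\mathfrak p$ by (C3), and the completed localization of $R_{c-1}$ is $\widehat{(R_c)_{\mathfrak p\cap R_c}}[[z_c]]$. In this ring, $\mathcal Q_c$ has order at least 1 exactly when $\mathcal G_c$ does. Conditions (C1)–(C3) persist. ∎

## 5. Semicontinuity

**Proposition 5.1.** *In a sound state, $F_c$ is closed, and $\nu_c$ is nonnegative and semicontinuous on $F_c$.*

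*Proof.* Closedness follows by induction on $c$ from the upper bounds in the definition of soundness.

Take a full chart at $x\in F_c$. Let $N$ be a common denominator of the $a_{c,H}(x)$, and put $m=\prod x_H^{Na_{c,H}(x)}$. For $\mathfrak p$ and $\eta$ as in Lemma 4.3,
$$\nu_c(\eta)=\min_{(g,d)\in\mathcal G_c}\frac{\operatorname{ord}_{\mathfrak p\cap R_c}(g^N/m^d)}{Nd}.\tag{5.1}$$
Hence $0\le\nu_c(\eta)\le\nu_c(x)$.

Now fix $\eta\in F_c$, with closure $Y$. Shrink $X$ around $\eta$ so that it is affine, $Y$ is regular, and each boundary member meeting $Y$ is principal and contains $Y$. By Lemma 2.1(a), it remains to exclude that $\mu_c(x)>\mu_c(\eta)$ on a dense set $\Omega\subset Y$. Suppose this happens, and choose a chart at each $x\in\Omega$.

*Step 1: uniform discrete data.* Let $\mathfrak p_x\subset R$ be the ideal of $Y$. It contains the $z_i$, the $x_H$, and the variables $y$ of the basis. So we can write
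$$S=k_x[[w,u]],\qquad R=S[[y]],\qquad\mathfrak p_x=(y,w).$$
In case (M) there are no $y$ and no $f_i$. The localized presentation is minimal, so the number $n$ of variables $(y,w)$ is the embedding dimension of $\mathcal O_{X,\eta}$.

In case (H), $r\le n$ and $\pi_B=(1-T)^nP_{\mathcal O_{X,\eta}}$. By Maclagan's theorem, only finitely many pairs $(r,B)$ occur. Passing to a dense subset of $\Omega$, we assume $(r,B)$ is constant.

In both cases the marks of $\mathcal P_0$, and hence those of $\mathcal G_c$, are now bounded independently of $x$. So the finite values $\mu_c(x)$ have a common denominator. There is therefore a rational $b>\mu_c(\eta)$ with $\mu_c(x)\ge b$ on $\Omega$. The numbers (4.1) are the same at all these $x$ and at $\eta$.

*Step 2: a limit of slices.* Set $u=0$, obtaining $\bar R_x=k_x[[y,w]]$ and $\bar A_x=\bar R_x/(\bar f_{i,x})$. By Lemma 3.2(b), the $\bar f_{i,x}$ satisfy (B1)–(B4).

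Choose an ultrafilter on $\Omega$ containing $\Omega\cap U$ for every nonempty open $U\subset Y$. "Almost all" refers to this ultrafilter. Let $K$ be the ultraproduct of the fields $k_x$. Taking coefficients gives a surjective ring homomorphism
$$\lim:\prod_x\bar R_x\longrightarrow R_\infty=K[[y,w]].$$
It commutes with partial derivatives and depends only on almost all factors. Put $f_i^\infty=\lim\bar f_{i,x}$ and $A_\infty=R_\infty/(f_i^\infty)$.

Conditions (B1) and (B4) pass to the limit. So does (B2), which in each degree is a rank condition over the residue field.

For (B3), let $g\in(f_i^\infty)$ be supported in $B$. Write $g=\lim g_x$ with $g_x\in(\bar f_{i,x})$, and fix $l$. For almost all $x$, the series $g_x$ is supported in $B$ modulo $\mathfrak m^l$. Lemma 3.2(a) then gives $g_x\in\mathfrak m^l$. So $g\in\mathfrak m^l$ for every $l$, and $g=0$.

Thus the $f_i^\infty$ form a basis, and
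$$P_{A_\infty}=P_{\mathcal O_{X,\eta}}.\tag{5.2}$$

*Step 3: $A_\infty$ is a formal point over $\eta$.* An element of $\mathcal O_{X,\eta}$ is defined at almost all $x$. Map it to $\bar A_x$, lift it to $\bar R_x$, and take the limit. This gives a well-defined local homomorphism $\mathcal O_{X,\eta}\to A_\infty$.

A fixed finite set of generators of the ideal of $Y$ generates the maximal ideal of each $\bar A_x$. It therefore generates that of $A_\infty$. Write $\widehat{\mathcal O}_{X,\eta}=k[[\xi]]/J_\eta$, and extend $k$ to a coefficient field $K'$ of $A_\infty$. We obtain a surjection $K'[[\xi]]/(J_\eta)\to A_\infty$. By (5.2) it is an isomorphism, which proves the claim.

*Step 4: $A_\infty$ has a $b$-witness.* Let $v_x$ be the witness constructed from the chart in Proposition 4.2. Then
$$\{v_x\ge a\}=\sum_{\gamma_1b_1+\dots+\gamma_cb_c+j\ge a}z^\gamma\mathfrak m^j.\tag{5.3}$$
Setting $u=0$ does not change the linear parts of elements of $\mathfrak p_x$, and linear independence passes to the limit. So the $z_i^\infty=\lim\bar z_{i,x}$ are part of a regular system of parameters. Let $v_\infty$ give them weights $b_i$, and give the other parameters weight 1.

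Modulo $u$, the ideal (5.3) is generated by a finite list of monomials in $\bar z,y,w$ that is independent of $x$. So lower bounds for $v_x$ pass to $v_\infty$. This gives $v_\infty(\mathcal P_0)\ge b_0$, where in case (M) we use fixed generators of $I$ on $X$.

It also gives $v_\infty(x_H^\infty)\ge b(H)$, where $x_H^\infty=\lim\bar x_{H,x}$. This element lifts an equation of $H$, since limits of units are units.

If $H\in O_i$ with $i\ge1$, then by (C1) the linear part of $x_H$ is independent of those of $z_1,\dots,z_{i-1}$. If $H\in E_c$, it is independent of those of $z_1,\dots,z_c$. These conditions also pass to the limit, and they give $v_\infty(x_H^\infty)\le b(H)$.

So $v_\infty$ is a $b$-witness on a formal point over $\eta$. A chart at $\eta$ extends to this formal point, and Proposition 4.2 gives $\mu_c(\eta)\ge b$. This contradicts the choice of $b$. ∎

## 6. Blowing up

Take a sound state of depth $c$. Let $C\subset F_c$ be a regular closed subscheme having normal crossings with $E_c$. Assume that $\nu_c$ has a constant value $\nu_c^*\in[0,\infty]$ on $C$.

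Each $|O_i(x)|$ is constant on $C$. So a member of $O_i$ meeting a component of $C$ contains it. Hence $C$ has normal crossings with $E$ and with each $E_i$. By Corollary 3.5, it is permissible.

Blow up $C$ and transform the state as follows. Keep $h^*$, $s_i$, $\nu_i^*$ and $N_i$. Transform each $E_i$, appending the exceptional divisor $D$, and pull back the old functions $a_{i,H}$. Over a component of $C$ with generic point $\eta$, put
$$a_{i,D}=\sum_{H\in E_i(\eta)}a_{i,H}(\eta)+\nu_i^*-1=\mu_i(\eta)-1\ge0.\tag{6.1}$$
If $\nu_c^*=\infty$, put $a_{c,D}=0$ instead. Primes denote the transformed objects.

**Lemma 6.1.** *The new state is sound. Let $x'\in Z_i'$ lie over $x\in C$, and take any chart of depth $i$ at $x$. Then $x'$ lies on the strict transform $V_i'$, and the chart transforms into a chart at $x'$. If $x'\in F_i'$ and the chart is full, then the new chart is full, $\mathcal G_i'$ is the transform of $\mathcal G_i$, and $\nu_i(x')\le\nu_i(x)$.*

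*Proof.* Nothing changes away from $C$, and neither $h$ nor $|O_i|$ increases. So soundness follows from the other assertions, which we prove by induction on $i$.

Regard $x'$ as a point of the blow-up of $\operatorname{Spec}R$. By Lemma 4.3, the centre lies in $V_i$ and in the cosupports of all marked sets of the chart. The set $\mathcal P_0$ transforms correctly by Proposition 3.4(c), or trivially in case (M).

For $i>0$, we know inductively that $x'\in V_{i-1}'$ and that the truncated chart transforms. Since $x'\in Z_i'$, Proposition 4.2 shows that the transform of $\mathcal N_{i-1}$ has order 1 at $x'$. Take $(g,d)$ as in (C3). On the projective fibre of $V_{i-1}'$ over $x$, its transform is given, up to a scalar, by a form
$$z_i^d+G_2z_i^{d-2}+\dots+G_d,$$
with the $G_l$ independent of $z_i$. This form has multiplicity at least $d$ at $x'$. Differentiating $d-1$ times in $z_i$ shows that $x'\in V_i'$.

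We can therefore choose the exceptional equation $t$ in $R_i$. Let $R_i'$ be the completed local ring of $V_i'$ at $x'$, and put
$$z_j'=z_j/t,\qquad m_j'=m_jt^{N_j(\nu_j^*-1)},\qquad x_D=t.$$
Put $x_H'=x_H/t$ if $H$ contains $C$ near $x$, and $x_H'=x_H$ otherwise. Normal crossings and (6.1) give (C1).

If $x'\in F_j'$, the transforms of all members of $O_j(x)$ pass through $x'$. Taking coefficients commutes with transforms. So, for $j<i$, the sets $\mathcal G_j'$ and $\mathcal N_j'$ are the transforms of $\mathcal G_j$ and $\mathcal N_j$. This gives (C2) and (C3). Likewise $\mathcal G_i'$ is the transform of $\mathcal G_i$ if $x'\in F_i'$.

Finally, suppose $x'\in F_i'$ and the chart is full. If $\nu_i^*=\infty$, all elements of $\mathcal G_i$ vanish and there is nothing to prove. Otherwise apply (5.1) at level $i$, with $N\nu_i^*$ integral. Each $g^N/m^d$ has order at least $N\nu_i^*d$ along the centre, and one of them has exactly that order at $x$.

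So the quotients by $t^{N\nu_i^*d}$ are regular at $x'$, and one of them has order at most $N\nu_i^*d$ there. These quotients are the $g'^N/m'^d$, where $m'=mt^{N(\nu_i^*-1)}$. Hence the new chart is full and $\nu_i(x')\le\nu_i^*=\nu_i(x)$. ∎

## 7. The algorithm

We define two mutually recursive procedures. Centres carry their reduced structure, and after each blow-up the state is transformed as in §6.

**Procedure $\mathsf A_c$** (empties $Z_c$). Put $E_c=\emptyset$. While $Z_c\ne\emptyset$, put $s_c=\max_{Z_c}|O_c(x)|$, reset all $a_{c,H}$ to zero, and run $\mathsf B_c$.

**Procedure $\mathsf B_c$** (empties $F_c$). While $F_c\ne\emptyset$, put $\nu_c^*=\max_{F_c}\nu_c$ and do one of the following.

1. If $\nu_c^*=\infty$, blow up $\{\nu_c=\infty\}$.
2. If $0<\nu_c^*<\infty$, choose $N_c$, run $\mathsf A_{c+1}$, and truncate to depth $c$.
3. If $\nu_c^*=0$, blow up the maximal locus on $F_c$ of
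$$\Gamma(x)=\max\{(-|\Lambda|,a(\Lambda),\Lambda):\Lambda\subset E_c(x),\ a(\Lambda)\ge1\}.$$

Here $a(\Lambda)=\sum_{H\in\Lambda}a_{c,H}(x)$. Triples are ordered lexicographically, and sets of boundary members $H_j$ are ordered by $\sum_{H_j\in\Lambda}2^j$. The choice of $N_c$ affects no centre, since witnesses do not involve it.

### All states are sound

On entering $\mathsf A_0$, charts exist by Lemma 3.1.

On entering $\mathsf A_{c+1}$, take a full chart at $x\in Z_{c+1}$ and define $m_c$ by the product in (C1). Then $\mathcal N_c$ has order 1, so it contains some $(g,d)$ with $\operatorname{ord}g=d$. Write $R_c=R_{c+1}[[z]]$ so that the coefficient of $z^d$ in $g$ is a unit. Solve $\partial_z^{d-1}g=0$ as $z=\phi\in R_{c+1}$, and put $z_{c+1}=z-\phi$. This gives (C3). There is no further condition, since $E_{c+1}=\emptyset$.

Resetting $s_c$ and the $a_{c,H}$ preserves charts of depth $c$, and makes them full on $F_c$.

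It remains to check that the centres satisfy the hypotheses of §6. They are closed, by Proposition 5.1 and the evident semicontinuity of $\Gamma$. Take a full chart at a point of the centre. By Lemma 4.3, the preimage of the centre is $V_c$ in case 1. In case 3 it is $V_c\cap\{x_H=0:H\in\Lambda\}$, for the maximizing $\Lambda$.

These are equalities of schemes, because the regular morphism $\operatorname{Spec}\widehat{\mathcal O}_{X,x}\to X$ preserves reducedness. By (C1), the centre is regular and has normal crossings with $E_c$.

### Termination

We first show that each procedure terminates if the procedures it calls do. For $\mathsf A_c$ this is clear, since $s_c$ decreases. Consider $\mathsf B_c$.

*Case 1* occurs at most once. Its centre is formally $V_c$, so no point of $F_c'$ lies over it.

*Case 2* strictly lowers $\max\nu_c$. Fix $x\in F_c$ and a full chart at $x$ at the start of $\mathsf B_c$. Let $L$ be the product of the marks in $\mathcal G_c$. By Lemma 6.1 and (6.1), all later exponents $a_{c,H}$ and all finite values of $\mu_c$ and $\nu_c$, at points of $F_c$ over $x$, lie in $\frac1L\mathbb N$. By Lemma 2.1(b), case 2 occurs finitely often.

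*Case 3* strictly lowers $\max\Gamma$. Let $x'\in F_c'$ lie over a point $x$ of the centre. Since $x'\in V_c'$, it misses the transform of some $H\in\Lambda$. By minimality of $|\Lambda|$, the new exponent $a(\Lambda)-1$ is less than $a_{c,H}(x)$.

A set at $x'$ not containing $D$ comes from a set at $x$ other than $\Lambda$, so its triple is smaller than the old maximum. A set containing $D$ has a smaller triple than the set at $x$ obtained by substituting $H$ for $D$. So $\max\Gamma$ drops. Moreover $|E_c(x')|\le|E_c(x)|$, and denominators do not grow. The triples thus lie in a well-ordered set, and case 3 occurs finitely often.

Consequently, a nonterminating run would contain an infinite nested chain of calls $\mathsf B_0,\mathsf B_1,\dots$. The images of their initial sets $F_c$ in the original scheme form a decreasing chain of nonempty closed sets. Let $x$ lie in all of them, and let $n$ be its embedding dimension. Blow-ups with regular centres do not increase embedding dimension. But a point with a chart of depth $c$ has embedding dimension at least $c$. Taking $c>n$ gives a contradiction.

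### Functoriality

Let $g:Y\to X$ be regular, and pull back the whole run. Completed local rings upstairs are formal points over their images. By §3 and Proposition 4.2, the functions $h$, $|O_i|$, $\nu_i$ and $\Gamma$ upstairs are the pullbacks of those downstairs. Reduced centres and transforms of states also commute with pullback.

Consider one iteration of any loop. If its maximal locus meets the image of $g$, the maximum upstairs is the same, and the same instruction is executed there. Otherwise, all centres of that iteration lie over a set with empty preimage. The iteration then pulls back to empty blow-ups and changes no data used later upstairs.

By induction on the nesting of calls, the pulled-back run, with these iterations deleted, is the run on $Y$. This argument does not require $Y$ to be qe.

## 8. Proofs of the main results

**Theorem B.** In case (M), put $E_0=E$, $s_0=0$ and $a_{0,H}=0$. This state is sound, and $F_0=Z_0$. Run $\mathsf B_0$. ∎

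**Theorem A.** While $\max h>1$, put $h^*=\max h$ and run $\mathsf A_0$. The centres are permissible and lie in the maximal locus of $h$, hence in the singular locus. Each round lowers $\max h$.

Let $x'$ lie over a point of $X$ of embedding dimension $n$. Then $h(x')/(1-T)^n$ is the Hilbert series of a graded quotient of a polynomial ring in $2n$ variables. These series are well ordered, so by Lemma 2.1(b) there are finitely many rounds. The scheme is now regular.

Put $h^*=1$, so that $Z_0$ is the whole scheme. Run $\mathsf A_0$ once more, but stop as soon as $s_0=0$. All these centres lie in the boundary. At the end the members of $O_0$ are empty, and $E_0$ is snc by (C1). This proves (1)–(3). The functoriality argument of §7 applies to these outer loops as well.

For (4), suppose the ambient boundary is snc at some stage, and work at a point of the centre $C$. Equations of the members containing $C$ extend to a minimal set of generators of the ideal of $C$. Equations of the other members restrict to part of a regular system of parameters on $C$. So $C$ has normal crossings with the ambient boundary in the usual sense. The next ambient boundary is therefore snc, and it restricts to the next boundary of $X$. ∎

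**Corollary C.** Part (b) holds because the pulled-back sequence is the run on $Y$, whose definition does not mention $g$.

For (a), apply Theorem A with $E=\emptyset$. Suppose a connected component of a centre contains a generic point of $X_j$. By normal flatness, its ideal is nilpotent near it. So it is the reduction of a connected component of $X_j$, and that component already has the required properties. Keep this component unchanged from then on, instead of blowing it up. The modified sequence is functorial, has nowhere dense centres, and gives the required result.

It remains to show that nothing is done when $X_{\rm red}$ is regular and $X$ is normally flat along it. We may assume $X$ is connected and not regular. Then $h$ is constant, so in any frame $V(J)=\operatorname{cosupp}f\subset V(y)$. Since $S$ injects into $R/J$, we get $V(J)=V(y)$. Thus $r$ is the embedding dimension at the generic point, and is independent of $x$.

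Suppose $\nu_0=\dots=\nu_{i-1}=1$ on $X$. If $\mu_i(x)>1$, a witness with $b_0=\dots=b_i>1$ shows that all $\operatorname{in}f_j$ are polynomials in $i$ linear forms. By (B4), this forces $i\ge r$. Hence $\nu_i=1$ on $X$ for all $i<r$.

For $i=r$, Lemma 4.3 gives $V_r=V(y)=\operatorname{cosupp}\mathcal G_r$. So $\nu_r=\infty$ on $X$. The first centre is therefore $X_{\rm red}$, and this blow-up is omitted. ∎
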